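\documentclass[12pt]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\divergence}{div}

\title{The square-root law of surface renewal for gas transfer across a free surface}
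\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Surface renewal theory (Higbie 1935, Danckwerts 1951) predicts that a stirred liquid absorbs gas at a rate proportional to the square root of the diffusivity $\eps$, but leaves the prefactor undetermined. We derive this law from the advection-diffusion equation for a class of random flows. The class contains the stochastic Navier--Stokes equations between stress-free surfaces in two dimensions and, with hyperviscosity, in three. The transfer velocity is $K\sqrt\eps+o(\sqrt\eps)$, where $K>0$ is given explicitly by the stretching history of surface elements. We apply the result to the surface divergence model and show that its coefficient is at most $(2/(\pi\sqrt3))^{1/2}\approx0.606$.
\end{abstract}

\section{Motivation}

Let a liquid fill a fixed region $M$ and move with a divergence-free, statistically stationary velocity $u$ that slips along the surface $\Sigma=\partial M$. A gas dissolves into it through $\Sigma$. The amount $\theta$ by which the concentration falls short of saturation satisfies
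\begin{equation}\label{eq:ade}
\partial_t\theta+u\cdot\nabla\theta=\eps\Delta\theta\,,\qquad\theta|_\Sigma=0\,,\qquad\theta(0,\cdot)=1\,.
\end{equation}
The quantities of interest are the mean deficit and the \emph{transfer velocity},
\[
m_\eps(t)\coloneqq\frac1{\abs M}\int_M\theta(t,x)\dd x\,,\qquad
k_\eps\coloneqq\frac{\abs M}{\abs\Sigma}\left(\int_0^\infty\E\,m_\eps(t)\dd t\right)^{-1}.
\]
By Duhamel's formula, $k_\eps$ is the ratio of the mean flux per unit area to the mean deficit in a liquid that consumes the gas at a constant, uniform rate.

Higbie \cite{Higbie} and Danckwerts \cite{Danckwerts} postulated that pieces of the surface absorb gas like a liquid at rest until eddies replace them with fresh liquid. This gives $k_\eps\approx K\sqrt\eps$, where $K$ depends on an assumed distribution of surface ages. The law is used to convert air-sea exchange rates from one gas to another \cite{Wanninkhof}. Its derivation, however, leaves two questions open. Does the law follow from \eqref{eq:ade} for an actual flow? If so, which property of the flow determines $K$? In practice, $K$ is fitted to statistics such as the divergence of the surface velocity; see \cite{McCready,Turney,Fredriksson}.

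Formal boundary layer theory expresses the uptake of a material surface element through the time integral of its squared area \cite{Levich,Angelo,Szeri}. For material surfaces in the interior and a fixed time interval, the corresponding $\sqrt\eps$ asymptotics were proved in \cite{SKJ}. The transfer velocity, by contrast, involves times of order $\eps^{-1/2}$. Over such times saturated liquid may come back to the surface, and this can change even the exponent (Remark~\ref{rem:fail}). The closest rigorous results for long times that we know of are those of Freidlin and Koralov \cite{FK} and of Koralov and Liu \cite{KL}. They obtain power laws and exponential limits for the exit times of perturbed diffusions that degenerate at the boundary. In terms of \eqref{eq:ade}, their setting corresponds to the ensemble mean of $\theta$ for velocities that are white in time. It does not include velocities with memory, such as solutions of a fluid equation.

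In this work we answer both questions for a class of Markovian flows that contains stochastic Navier--Stokes flows. We prove that
\[
k_\eps=\av{\sqrt{\frac{\eps}{\pi\tau}}}+o(\sqrt\eps)\,,\qquad\tau=\int_{-\infty}^0J_t^2\dd t\,,
\]
and that the leading term is not zero. Here $J_t$ is the area of a surface element at time $t$ relative to its present area, and the brackets denote the average over the surface and the ensemble. We also show that individual realizations of the flow saturate at this deterministic rate. Throughout, the shape of the surface and the law of the flow are held fixed as $\eps\to0$.

\section{Mathematical setting}\label{sec:setting}

Let $d\ge2$ and $\T=\R/2\pi\mathbb Z$. Let $M$ be the closure of a bounded, connected, smooth domain in $\R^d$ or in $\T^{d-1}\times\R$. A \emph{stationary flow} is a stationary process $(u_t)_{t\in\R}$ with $\E\norm{u_0}_{C^1}<\infty$ and with c\`adl\`ag paths in the space of divergence-free $C^2$ fields tangent to $\Sigma$. Its flow map $\Phi_t$ from time $0$ to time $t$ preserves $\Sigma$. The \emph{surface divergence} and the area Jacobian of $\Phi_t|_\Sigma$ are
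\[
\beta_t\coloneqq\divergence_\Sigma u_t\,,\qquad J_t(a)\coloneqq\exp\int_0^t\beta_s(\Phi_sa)\dd s\,,\quad a\in\Sigma\,.
\]
We abbreviate
\[
I_t\coloneqq\int_0^t(1+\norm{u_s}_{C^1})\dd s\,,\qquad\av f\coloneqq\frac1{\abs\Sigma}\,\E\int_\Sigma f\dd A\,.
\]

A stationary flow is \emph{Markovian} if $u_t$ is a continuous function of $\xi_t$, where $\xi$ is a stationary c\`adl\`ag Markov process on a Polish space $\X$. We write $\mu$ for the law of $\xi_0$. A subscript on $\E$ or $\PP$ prescribes the initial state; without one, the process is stationary. We make three assumptions, none of which involves $\eps$. The first controls large velocities. It holds with $V=1$ if $u$ is bounded in $C^2$.

\begin{assumption}\label{ass:moments}
There are a measurable $V\colon\X\to[1,\infty)$ and constants $b,C_0>0$ and $\vartheta\in(0,1)$ such that
\[
\E_\xi\bigl[e^{bI_1}V(\xi_1)\bigr]\le C_0V(\xi)^\vartheta\qquad\text{for all }\xi\in\X\,.
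\]
Moreover, $\sup_{0\le t\le1}\norm{u_t}_{C^2}$ is bounded in probability, uniformly for initial states in any sublevel set of $V$.
\end{assumption}

Write $V_n=V(\xi_n)$. Iteration and Jensen's inequality give, for integers $n\ge1$,
\begin{equation}\label{eq:moments}
\begin{gathered}
\E_\xi\bigl[e^{bI_n}V_n\bigr]\le C_0^nV(\xi)^\vartheta\,,\qquad
\E_\xi I_n\le C(n+\log V(\xi))\,,\\
\E_\xi\log V_n\le\vartheta\log V(\xi)+C\,,\qquad
\E_\xi V_n\le2^{-n}V(\xi)+C\,.
\end{gathered}
\end{equation}
In particular $\int V\dd\mu<\infty$, and $I_1$ has finite moments of all orders. The second part of the assumption extends to every interval $[0,n]$.

The pair $Z_t=(\xi_t,\Phi_tx)$ is a Markov process that describes one fluid particle. The second assumption asks that it be irreducible in the interior and, separately, on the surface. We normalize total variation so that mutually singular laws have distance one.

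\begin{assumption}\label{ass:irred}
Let $R\ge1$, and let $S$ be a compact subset of the interior of $M$ or a connected component of $\Sigma$. Then there are $n\in\mathbb N$ and $c>0$ such that the laws of $Z_n$ from any two initial states in $\{V\le R\}\times S$ have total variation distance at most $1-c$.
\end{assumption}

The same bound then holds at all later times. By Harris' theorem, recalled in Appendix~\ref{app:harris}, the chain $(Z_n)$ has a unique invariant law $\varpi_S$ over each component $S$ of $\Sigma$. The third assumption says that the surface flow is compressible: it preserves no area form $e^\phi\dd A$.

\begin{assumption}\label{ass:compr}
For no component $S$ of $\Sigma$ is there a measurable $\phi\colon\X\times S\to\R$ such that $\log J_1=\phi(Z_0)-\phi(Z_1)$ almost surely when $Z_0$ has law $\varpi_S$.
\end{assumption}

Our principal example lives in the layer $M=\T^{d-1}\times[0,\pi]$, with $d\in\{2,3\}$. Let $\HH^r$ consist of the mean-zero, divergence-free $H^r$ fields on $\T^d$ whose last component is odd in $x_d$ and whose other components are even in $x_d$. Its norm is $\norm u_r=\norm{(-\Delta)^{r/2}u}_{L^2}$. The symmetry encodes the stress-free conditions $u_d=0$ and $\partial_du_j=0$, $j<d$, on $\Sigma$. Consider
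\begin{equation}\label{eq:sns}
\dd u+\bigl(\mathcal Au+\Pi(u\cdot\nabla u)\bigr)\dd t=\sigma(-\Delta)^{-\alpha/2}\dd\mathcal W\,,
\end{equation}
where $\Pi$ is the Leray projection, $\mathcal W$ is a cylindrical Wiener process on $\HH^0$, $\sigma>0$ and $\alpha\ge6$. We take $\mathcal A=-\nu\Delta$ if $d=2$ and $\mathcal A=-\nu\Delta+\nu'\Delta^2$ if $d=3$, with arbitrary $\nu,\nu'>0$. These are stress-free versions of the models used for scalar mixing in \cite{BBPS}.

\section{The age of the surface}

For a stationary flow, define the \emph{age} of the surface at $a\in\Sigma$ and the \emph{renewal constant} by
\begin{equation}\label{eq:K}
\tau(a)\coloneqq\int_{-\infty}^0J_t(a)^2\dd t\in(0,\infty]\,,\qquad K\coloneqq\av{(\pi\tau)^{-1/2}}.
\end{equation}
No fluid particle ever leaves $\Sigma$. The age can nevertheless be finite, because the present surface may have grown out of much smaller pieces. The constant $K$ is tied to the finite-time quantity
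\[
F(T)\coloneqq\av{\Bigl(\int_0^TJ_t^2\dd t\Bigr)^{1/2}}.
\]
Up to normalization, this is the expected area of $\Sigma$ in the geometry of mixing of \cite{KK}.

\begin{lemma}\label{lem:K}
For every stationary flow,
\[
K=\frac2{\sqrt\pi}\lim_{T\to\infty}\frac{F(T)}T=\av{\Bigl(\pi\int_0^\infty J_t^2\dd t\Bigr)^{-1/2}}<\infty\,.
\]
\end{lemma}

\begin{proof}
Let $f(u,a)\ge0$ be a function of the whole path $u$ and of a surface point. The substitution $a\mapsto\Phi_sa$ and stationarity give
\begin{equation}\label{eq:shift}
\av{J_s(a)\,f(u_{s+\cdot},\Phi_sa)}=\av{f(u,a)}.
\end{equation}
(A similar change of measure is used for Pickands' constants in \cite{DY}.) Hence $\av{\sup_{[0,T]}J}\le1+T\av{\abs{\beta_0}}$, and $F(T)$ is finite. Next,
\[
\Bigl(\int_0^TJ_t^2\dd t\Bigr)^{1/2}=\frac12\int_0^T\frac{J_s^2\dd s}{(\int_0^sJ_t^2\dd t)^{1/2}}=\frac12\int_0^T\frac{J_s^2\dd s}{(\int_s^TJ_t^2\dd t)^{1/2}}\,.
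\]
The Jacobian of the shifted flow at $\Phi_sa$ is $J_{s+t}(a)/J_s(a)$, so \eqref{eq:shift} yields
\[
F(T)=\frac12\int_0^T\av{\Bigl(\int_{-s}^0J_t^2\dd t\Bigr)^{-1/2}}\dd s=\frac12\int_0^T\av{\Bigl(\int_0^sJ_t^2\dd t\Bigr)^{-1/2}}\dd s\,.
\]
Both integrands are non-increasing in $s$, and therefore finite for $s>0$. Dominated convergence as $s\to\infty$ finishes the proof.
\end{proof}

Our main result, proved in Section~\ref{sec:proof}, identifies $K$ as the prefactor in the square-root law.

\begin{theorem}\label{thm:main}
Let $u$ be a Markovian flow satisfying Assumptions~\ref{ass:moments}--\ref{ass:compr}. Then $K>0$ and
\begin{equation}\label{eq:law}
k_\eps=K\sqrt\eps+o(\sqrt\eps)\,,\quad\eps\to0\,.
\end{equation}
Moreover, for every $s>0$,
\begin{equation}\label{eq:quenched}
m_\eps\bigl(s/\sqrt\eps\bigr)\longrightarrow\exp\Bigl(-\frac{\abs\Sigma}{\abs M}Ks\Bigr)\quad\text{in }L^2(\PP)\,,\quad\eps\to0\,.
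\end{equation}
\end{theorem}

The hypotheses are verified for \eqref{eq:sns} in Appendix~\ref{app:sns}.

\begin{theorem}\label{thm:sns}
The stationary solution of \eqref{eq:sns} satisfies Assumptions~\ref{ass:moments}--\ref{ass:compr}. Hence \eqref{eq:law} and \eqref{eq:quenched} hold for it, with $K>0$.
\end{theorem}

\section{Renewal models and surface divergence models}

Formula \eqref{eq:K} has the form that Higbie and Danckwerts postulated. They took the age to be uniformly and exponentially distributed, respectively. Neither distribution can occur for $\tau$, since $\av{\sqrt\tau}=\infty$ for every stationary flow. Indeed, \eqref{eq:shift} gives $\av{\sqrt\tau}\ge F(T)$ for all $T$. This is unbounded if $K>0$, and $\tau=\infty$ almost everywhere if $K=0$.

The \emph{surface divergence model} \cite{McCready} avoids ages altogether and sets
\[
k_\eps\approx c\,\sqrt{\eps\,\beta_{\mathrm{rms}}}\,,\qquad\beta_{\mathrm{rms}}\coloneqq\av{\beta_0^2}^{1/2}.
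\]
The coefficient $c$ is fitted to data, and reported values range from about $0.2$ to about $0.7$; see \cite{McCready,Turney,Fredriksson} and the references there. In the setting of Theorem~\ref{thm:main}, its limit as $\eps\to0$ is $K/\sqrt{\beta_{\mathrm{rms}}}$. This ratio obeys a universal bound.

\begin{theorem}\label{thm:bound}
Every stationary flow satisfies
\[
K\le c_*\sqrt{\beta_{\mathrm{rms}}}\,,\qquad c_*\coloneqq\Bigl(\frac2{\pi\sqrt3}\Bigr)^{1/2}=0.6062\ldots\,,
\]
and there is a nonzero steady flow for which equality holds.
\end{theorem}

\begin{proof}
Put $\psi(t)=\sqrt{J_t}$ on $[0,T]$. Extend it by $e^{t/2}$ for $t<0$ and by $\sqrt{J_T}\,e^{(T-t)/2}$ for $t>T$. By \eqref{eq:shift},
\[
\av{\int_\R\psi^2}=T+2\,,\qquad4\av{\int_\R\dot\psi^2}=T\beta_{\mathrm{rms}}^2+2\,.
\]
The inequality of Sz.-Nagy \cite{Nagy} states that $\int\psi^4\le3^{-1/2}(\int\dot\psi^2)^{1/2}(\int\psi^2)^{3/2}$ for $\psi\in H^1(\R)$. Taking square roots, averaging and applying H\"older's inequality, we find
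\[
F(T)\le12^{-1/4}\,(T\beta_{\mathrm{rms}}^2+2)^{1/4}\,(T+2)^{3/4}\,.
\]
The bound now follows from Lemma~\ref{lem:K}.

For equality, take $u=(2\abs x^2-1)e_3-x_3x$ in the unit ball of $\R^3$. On the sphere, $z=x_3$ is uniformly distributed in $[-1,1]$, and $\dot z=1-z^2$, $\beta=-2z$. Thus $\beta_{\mathrm{rms}}=2/\sqrt3$ and $J_t=(1-z_t^2)/(1-z_0^2)$. With $h(z)=\int_{-1}^z(1-r^2)\dd r$ we get $\tau=h/(h')^2$. Therefore $K=\sqrt{h(1)/\pi}=2/\sqrt{3\pi}=c_*\sqrt{\beta_{\mathrm{rms}}}$.
\end{proof}

The extremal surface motion is that of a slowly rising spherical bubble, and $K\sqrt\eps$ is then Levich's transfer coefficient for the liquid outside the bubble \cite{Levich}.

\begin{remark}\label{rem:fail}
Inside the ball, the same flow shows that Theorem~\ref{thm:main} needs some irreducibility. The function $\chi=(1-\abs x^2)(x_1^2+x_2^2)$ is a first integral and vanishes on $\Sigma$. Hence $\frac{\dd}{\dd t}\int\theta\chi=\eps\int\theta\Delta\chi\ge-C\eps$, and $k_\eps=O(\eps)$ although $K>0$. Accordingly, we claim optimality of $c_*$ among all stationary flows, not within the class of Theorem~\ref{thm:main}.
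\end{remark}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Overview}

Let $B$ be a Brownian motion independent of the flow, and let
\[
\dd X_t=u_t(X_t)\dd t+\sqrt{2\eps}\dd B_t\,,\qquad X_0=x\,,
\]
up to the first time $\zeta$ at which $X$ hits $\Sigma$. We write $\PP^B_x$ and $\E^B_x$ when the flow is held fixed. Since $u$ is divergence-free, \eqref{eq:ade} is the forward equation of the killed process. Thus $0\le\theta\le1$ and
\begin{equation}\label{eq:rep}
\int_M\theta(t,x)f(x)\dd x=\int_M\E^B_x[f(X_t);\,\zeta>t]\dd x\,.
\end{equation}
We set
\[
Q(t)\coloneqq\int_M(1-\theta(t,x))\dd x\,,\qquad g_t(z)\coloneqq\PP_z(\zeta>t)\,,\qquad G(t)\coloneqq\E\,m_\eps(t)\,,
\]
where $z=(\xi,x)$. Then $G(t)$ is the mean of $g_t$ with respect to $\mu\otimes\dd x/\abs M$. The proof has three steps.
\begin{enumerate}[(i)]
\item On a fixed time interval, the rescaled depth of $X$ is close to a time-changed Brownian motion. This determines the uptake $Q$ of fresh liquid.
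\item Surface elements shrink on average, so the surface repels nearby particles. This allows us to apply Harris' theorem uniformly in $\eps$. It shows that $g_t$ is almost constant outside a layer of width $O(\sqrt\eps)$, for all $t$ at once.
\item Over a long but fixed interval, most of the absorbed gas leaves that layer. Hence $G$ decreases by almost the same factor over each such interval.
\end{enumerate}

Fix a smooth function $y\colon M\to[0,\frac12]$ that is positive in the interior and equals the distance to $\Sigma$ near $\Sigma$. On $\Sigma$, the function $u\cdot\nabla y$ vanishes, and by incompressibility its inward normal derivative is $-\beta$. Hence, for $x\in M$ and $a\in\Sigma$,
\begin{equation}\label{eq:taylor}
\begin{aligned}
\abs{u\cdot\nabla y(x)}&\le C\norm u_{C^1}\,y(x)\,,\\
\abs{u\cdot\nabla y(x)+\beta(a)y(x)}&\le C\norm u_{C^2}\abs{x-a}\,y(x)\,.
\end{aligned}
\end{equation}
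With $B^*_t=\sup_{s\le t}\abs{B_s}$, Gr\"onwall's lemma gives
\begin{equation}\label{eq:gronwall}
\begin{gathered}
y(\Phi_tx)\ge e^{-CI_t}y(x)\,,\qquad\abs{\Phi_tx-\Phi_ta}\le e^{CI_t}\abs{x-a}\,,\\
\abs{X_t-\Phi_tx}\le\sqrt{2\eps}\,e^{CI_t}B_t^*\quad\text{for }t\le\zeta\,.
\end{gathered}
\end{equation}
We always take $\eps\le\frac12$. Constants $C$ and $c$ may vary between occurrences but never depend on $\eps$.

\subsection{Step 1: Finite exposure times}

The next lemma is the analogue, for an absorbing boundary, of the main theorem of \cite{SKJ}. As in that paper, the diffusion is replaced by a Gaussian process of which only the accumulated variance matters.

\begin{lemma}\label{lem:finite}
Fix $T>0$ and a realization of the flow. For $a\in\Sigma$, $r\ge0$ and $x=a+r\sqrt\eps\,\nabla y(a)$,
\begin{equation}\label{eq:hit}
\lim_{\eps\to0}\PP^B_x(\zeta\le T)=\erfc\biggl(\frac r2\Bigl(\int_0^TJ_t(a)^2\dd t\Bigr)^{-1/2}\biggr).
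\end{equation}
The limit is uniform in $a$, in bounded $r$, and over flows with a common bound on $\sup_{[0,T]}\norm{u_t}_{C^2}$. Moreover, with $C$ depending only on $M$,
\begin{equation}\label{eq:Q}
\lim_{\eps\to0}\frac{Q(T)}{\sqrt\eps}=\frac2{\sqrt\pi}\int_\Sigma\Bigl(\int_0^TJ_t^2\dd t\Bigr)^{1/2}\dd A\,,\qquad Q(T)\le C\sqrt\eps\,(1+I_T)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_t=J_t(a)\,y(X_t)/\sqrt\eps$. For $t\le\zeta$, It\^o's formula gives
\[
\dd Y_t=\frac{J_t}{\sqrt\eps}\bigl(\beta_t(\Phi_ta)\,y+u_t\cdot\nabla y+\eps\Delta y\bigr)(X_t)\dd t+\sqrt2\,J_t\nabla y(X_t)\cdot\dd B_t\,.
\]
By \eqref{eq:gronwall}, $\abs{X_t-\Phi_ta}=O(\sqrt\eps\,(r+B_T^*))$. By \eqref{eq:taylor}, the drift is therefore $O(\sqrt\eps\,(1+r+B_T^*)^2)$. Together with Doob's inequality, this shows that $\sup_{t\le T\wedge\zeta}\abs{Y_t-\overline Y_t}\to0$ in probability, where
\[
\overline Y_t\coloneqq r+\sqrt2\int_0^tJ_s\nabla y(\Phi_sa)\cdot\dd B_s\,.
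\]
So $\min_{[0,T]}\overline Y\le o(1)$ on $\{\zeta\le T\}$, and $\min_{[0,T]}\overline Y\ge-o(1)$ on the complement. The process $\overline Y$ is a Brownian motion run with the deterministic clock $2\int_0^tJ_s^2\dd s$. Its minimum has a bounded density, and the reflection principle gives \eqref{eq:hit}. All these estimates have the stated uniformity.

By \eqref{eq:rep}, $Q(T)=\int_M\PP^B_x(\zeta\le T)\dd x$. By \eqref{eq:gronwall}, the integrand is at most $Ce^{-cy(x)^2/\eps}$, with $c$ depending on $I_T$. Dominated convergence in the coordinates $(a,r)$ and the identity $\int_0^\infty\erfc=\pi^{-1/2}$ give the limit in \eqref{eq:Q}.

Finally, $\chi=1-e^{-y/\sqrt\eps}$ vanishes on $\Sigma$, so by \eqref{eq:taylor}
\[
\frac{\dd}{\dd t}\int_M\theta\chi=\int_M\theta\,(u\cdot\nabla\chi+\eps\Delta\chi)\ge-C\sqrt\eps\,(1+\norm{u_t}_{C^1})\,.
\]
Since $\chi\le1$ and $\int_M(1-\chi)\le C\sqrt\eps$, the bound in \eqref{eq:Q} follows.
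\end{proof}

As $\theta\le1$, the increment $Q(t+N)-Q(t)$ is at most the uptake $Q(N)$ of the flow shifted by $t$. For $t\ge0$ and $N\in\mathbb N$ we thus have
\begin{equation}\label{eq:Qmean}
\norm{Q(t+N)-Q(t)}_{L^2(\PP)}\le CN\sqrt\eps\,,\qquad\lim_{\eps\to0}\frac{\E\,Q(N)}{\sqrt\eps}=\frac{2\abs\Sigma}{\sqrt\pi}F(N)\,.
\end{equation}

\subsection{Step 2: Loss of memory outside the boundary layer}

\subsubsection{Surface elements shrink}

\begin{lemma}\label{lem:shrink}
We have $K>0$, and there are $\lambda,C_1>0$ such that
\[
\E_z\log J_n\le-\lambda n+C_1(1+\log V(\xi))\qquad\text{for all }z=(\xi,a)\in\X\times\Sigma\,,\ n\in\mathbb N\,.
\]
\end{lemma}

\begin{proof}
Fix a component $S$ of $\Sigma$, and let $P$ be the kernel of $(Z_n)$ on $\X\times S$. Put $f(z)=\E_z\log J_1$ and $\lambda_S=\int f\dd\varpi_S$. By \eqref{eq:moments} we have $\abs f\le CV$, so Harris' theorem gives $\abs{P^jf-\lambda_S}\le Ce^{-cj}V$. We use this bound for $j\ge j_0\coloneqq\lceil c^{-1}\log V\rceil$. For the remaining terms we use $\sum_{j<j_0}\abs{P^jf}\le C\,\E_\xi I_{j_0}$ and \eqref{eq:moments}. The result is
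\begin{equation}\label{eq:poisson}
\sum_{j\ge0}\abs{P^jf-\lambda_S}\le C(1+\log V)\,.
\end{equation}
Since $\E_z\log J_n=\sum_{j<n}P^jf(z)$, the stated inequality follows once we know that $\lambda_S<0$.

Start the chain from the product of $\mu$ and normalized area on $S$. With $\phi=\sum_{j\ge0}(P^jf-\lambda_S)$, the sequence
\[
\MM_n=\log J_n-n\lambda_S+\phi(Z_n)-\phi(Z_0)
\]
is a martingale, and $\phi(Z_n)$ is bounded in $L^2$ by \eqref{eq:poisson}. The total area of $S$ is constant, so $\E J_n=1$ and $\E\log^+J_n\le1$. This forces $\lambda_S\le0$. Suppose that $\lambda_S=0$. Then $\sup_n\E\MM_n^+<\infty$, so $\MM_n$ converges almost surely and its increments tend to zero. On the other hand, the law of $Z_n$ tends to $\varpi_S$ in total variation. Hence the law of $\MM_{n+1}-\MM_n$ tends to the law of $\MM_1$ under $\varpi_S$. Thus $\MM_1=0$ almost surely under $\varpi_S$, which contradicts Assumption~\ref{ass:compr}.

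The increments of $\MM_n$ and of $I_n$ are bounded in $L^2$. The martingale strong law and the Borel--Cantelli lemma therefore give $t^{-1}\log J_t\to\lambda_S<0$ almost surely. So $\int_0^\infty J_t^2\dd t<\infty$, and $K>0$ by Lemma~\ref{lem:K}.
\end{proof}

\subsubsection{A Lyapunov function}

Negative powers of the distance to a repelling invariant set are standard Lyapunov functions; see \cite{BS} and, for estimates uniform in the diffusivity, \cite{BBPS}. We use the regularized depth $\rho\coloneqq(y^2+\eps)^{1/2}\le1$. The functions $\eps\abs{\nabla\log\rho}^2$ and $\eps\abs{\Delta\log\rho}$ are bounded uniformly in $\eps$, and $\abs{u\cdot\nabla\log\rho}\le C\norm u_{C^1}$. By It\^o's formula,
\begin{equation}\label{eq:logrho}
\log\frac{\rho(x)}{\rho(X_{t\wedge\zeta})}\le C_2I_t+\MM_t\,,
\end{equation}
where $\MM$ is now a continuous martingale with quadratic variation at most $C_2t$.

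Fix $p\ge\max\{1,\,C_2/b,\,C_1/(1-\vartheta)\}$. By \eqref{eq:moments} and Lemma~\ref{lem:shrink}, we can fix an integer $T$ so large that
\begin{equation}\label{eq:D0}
D_0\coloneqq p\log(V_T/V_0)+\log J_T\quad\text{satisfies}\quad\E_zD_0\le-3\quad\text{for all }z\in\X\times\Sigma\,.
\end{equation}
Let $x_*$ be a maximum point of $y$, and let $H\ge1$. Define a Markov kernel $\widetilde P$ on $\X\times M$ as follows. From $z=(\xi,x)$, run the process for time $T$. If $y(x)\le H\sqrt\eps$ or $\zeta\le T$, the new state is $\widetilde Z=(\xi_T,x_*)$, and we speak of a \emph{restart}. Otherwise it is $\widetilde Z=(\xi_T,X_T)$. For $\gamma>0$, set
\[
W(\xi,x)\coloneqq\bigl(V(\xi)^p/\rho(x)\bigr)^\gamma\ge1\,.
\]
For $\gamma\le1/(2p)$, we combine \eqref{eq:logrho} and \eqref{eq:moments} with the inequalities of Cauchy--Schwarz and Jensen to obtain
\begin{equation}\label{eq:crude}
\begin{aligned}
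\widetilde PW(z)\le\E_zW(\xi_T,X_{T\wedge\zeta})&\le\rho(x)^{-\gamma}\,\E_z\bigl[(V_Te^{bI_T})^{p\gamma}e^{\gamma\MM_T}\bigr]\\
&\le\bigl(C_3V(\xi)^{-(1-\vartheta)p}\bigr)^\gamma\,W(z)\,,
\end{aligned}
\end{equation}
where $C_3=C_0^{pT}e^{C_2T}$.

\begin{lemma}\label{lem:drift}
There are $\gamma\in(0,1/(4p)]$ and $H,C\ge1$, independent of $\eps$, such that $\widetilde PW\le e^{-\gamma}W+C$.
\end{lemma}

\begin{proof}
Choose $R$ with $C_3R^{-(1-\vartheta)p}\le e^{-1}$. If $V(\xi)>R$, the claim follows from \eqref{eq:crude}, whatever $\gamma$ and $H$ are. Assume from now on that $V(\xi)\le R$. By \eqref{eq:moments}, $\abs{D_0}$ then has a uniformly bounded exponential moment. In view of \eqref{eq:D0}, we can fix $\gamma\le1/(4p)$ such that $\E_{\xi,a}e^{\gamma D_0}\le1-2\gamma$ for all such $\xi$ and all $a\in\Sigma$.

Suppose that $H\sqrt\eps<y(x)\le\delta$, and let $a$ be the point of $\Sigma$ nearest to $x$. Define $D$ by $W(\widetilde Z)=e^{\gamma D}W(z)$. Consider the event that $B_T^*$ and $\sup_{[0,T]}\norm{u_t}_{C^2}$ are at most $R_1$. On it, \eqref{eq:taylor} and \eqref{eq:gronwall} give
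\[
y(\Phi_tx)=\frac{y(x)}{J_t(a)}\bigl(1+O(\delta)\bigr)\,,\qquad\abs{X_t-\Phi_tx}=O\bigl(y(x)/H\bigr)\,,\qquad t\le T\wedge\zeta\,,
\]
with constants depending on $R_1$. For small $\delta$ and large $H$, it follows that $\zeta>T$ and $D=D_0+O(\delta+1/H)$ on this event, where $D_0$ is taken at $a$. By Assumption~\ref{ass:moments}, the probability of the event tends to one uniformly as $R_1\to\infty$. Hence $D-D_0\to0$ in probability as $\delta\to0$ and $H\to\infty$, uniformly in $z$ and $\eps$. Moreover, $\E_ze^{2\gamma D}\le C$ by \eqref{eq:crude} with $2\gamma$ in place of $\gamma$. We may therefore fix $\delta$ and $H$ so that $\E_ze^{\gamma D}\le1-\gamma\le e^{-\gamma}$.

In the two remaining cases, $\widetilde PW$ is bounded. If $y(x)>\delta$, this follows from \eqref{eq:crude}. If $y(x)\le H\sqrt\eps$, then $\widetilde PW(z)\le y(x_*)^{-\gamma}\,\E_\xi V_T\le C$.
\end{proof}

We keep these values of $\gamma$ and $H$. Note that $W\le V^{1/4}y^{-\gamma}$ and $\int_My^{-\gamma}\dd x<\infty$.

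\subsubsection{Irreducibility survives weak diffusion}

\begin{lemma}\label{lem:small}
For every $R$ there are $n\in\mathbb N$ and $c'>0$ such that, for all small $\eps$ and all $z,z'\in\{W\le R\}$, the laws $\widetilde P^n(z,\cdot)$ and $\widetilde P^n(z',\cdot)$ have total variation distance at most $1-c'$.
\end{lemma}

\begin{proof}
For small $\eps$, the set $\{W\le R\}$ lies in a fixed set $\{V\le R'\}\times S$ with $S$ compact in the interior. Choose $t=nT$ and $c$ so that the bound of Assumption~\ref{ass:irred} holds on this set at time $t$. Choose $R_1$ so that $\mathcal G=\{\sup_{[0,t]}\norm{u_s}_{C^2}\le R_1\}$ has probability at least $1-c/4$ from every initial state in it. For measurable $\Gamma$, put
\[
\widehat P_z(\Gamma)\coloneqq\PP_z\bigl(\mathcal G,\ B_t^*\le1,\ (\xi_t,\Phi_tx+\sqrt{2\eps}B_t)\in\Gamma\bigr)\,.
\]
We condition on $B$ and apply Assumption~\ref{ass:irred} to a translate of $\Gamma$. This gives
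\begin{equation}\label{eq:overlap}
\widehat P_z(\Gamma)+\widehat P_{z'}(\Gamma^c)\ge\tfrac c2\,\PP(B_t^*\le1)\,.
\end{equation}
Now fix a flow in $\mathcal G$. By \eqref{eq:gronwall}, the tube of radius $\sqrt{2\eps}$ around $(\Phi_sx)_{s\le t}$ lies in $\{y>H\sqrt\eps\}$ for small $\eps$. So no restart occurs while $X$ stays in the tube. There, $(X_s-\Phi_sx)/\sqrt{2\eps}$ is a Brownian motion with a drift bounded by $CR_1$. Extend this drift by zero outside the unit ball. The reciprocal of its Girsanov density has expectation at most $e^{CR_1^2t}$. The Cauchy--Schwarz inequality thus gives $\widehat P_z(\Gamma)^2\le e^{CR_1^2t}\,\widetilde P^n(z,\Gamma)$. With \eqref{eq:overlap}, we get $\widetilde P^n(z,\Gamma)+\widetilde P^n(z',\Gamma^c)\ge c'$ for all $\Gamma$, which is the claim.
\end{proof}

By Lemmas~\ref{lem:drift} and~\ref{lem:small} and Harris' theorem, $\widetilde P$ has an invariant law $\widetilde\varpi$ for all small $\eps$, and
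\begin{equation}\label{eq:harris}
\Bigl\lvert\widetilde P^jf-\int f\dd\widetilde\varpi\Bigr\rvert\le Ce^{-cj}W\qquad\text{whenever }\abs f\le W\,.
\end{equation}

\subsubsection{The survival probability is almost constant}

\begin{proposition}\label{prop:flat}
There is a constant $C$ such that, for all small $\eps$, all $t\ge0$ and all $z$,
\begin{align}
\abs{g_t(z)-G(t)}&\le C\eps^{\gamma/2}W(z)\,,\label{eq:flat1}\\
\Bigl\lVert\int_M\abs{g_t(\cdot,x)-G(t)}\dd x\Bigr\rVert_{L^2(\mu)}&\le C\sqrt\eps\,\abs{\log\eps}\,.\label{eq:flat2}
\end{align}
\end{proposition}

\begin{proof}
Since $G(t)$ is the mean of $g_t$ and the mean of $W$ is bounded, it suffices to prove each bound with some constant in place of $G(t)$. Let $\kappa_n(z)$ be the probability of a restart during the first $n$ steps. By the Markov property,
\begin{equation}\label{eq:restart}
\abs{g_t-\widetilde P^ng_{t-nT}}\le\kappa_n\quad(t\ge nT)\,,\qquad\abs{g_t-1}\le\kappa_n\quad(t\le nT)\,.
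\end{equation}

We claim that $\kappa_1\le C\eps^{\gamma/2}W$. If $y(x)\le H\sqrt\eps$, this holds because $\eps^{\gamma/2}W\ge(1+H^2)^{-\gamma/2}$. Otherwise it follows from \eqref{eq:crude} and Markov's inequality, because $W\ge\eps^{-\gamma/2}$ on $\X\times\Sigma$. Iterating \eqref{eq:restart} with $n=1$, we can write $g_t=1+\sum_j\widetilde P^je_j$, where the sum is finite and $\abs{e_j}\le\kappa_1$. Applying \eqref{eq:harris} to each term proves \eqref{eq:flat1}.

For \eqref{eq:flat2}, choose $n=O(\abs{\log\eps})$ with $e^{-cn}\le\eps$ in \eqref{eq:harris}. By \eqref{eq:restart}, $g_t$ differs from a constant by at most $\kappa_n+C\eps W$. The first restart is caused either by $\zeta\le nT$, or by the surviving particle lying in $\{y\le H\sqrt\eps\}$ at one of the times $0,T,\dots,(n-1)T$. By \eqref{eq:rep} and $\theta\le1$,
\[
\int_M\kappa_n(\xi,x)\dd x\le\E_\xi Q(nT)+Cn\sqrt\eps\,.
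\]
By \eqref{eq:Qmean}, the right-hand side has $L^2(\mu)$ norm at most $Cn\sqrt\eps$.
\end{proof}

\subsection{Step 3: Long exposure times}

\subsubsection{The mean deficit}

Fix $N\in\mathbb N$. By \eqref{eq:rep}, the Markov property and stationarity,
\[
G(t)-G(t+N)=\frac1{\abs M}\,\E\int_M\bigl(1-\theta(N,x)\bigr)\,g_t(\xi_N,x)\dd x\,.
\]
We replace $g_t$ by $G(t)$ on the right. The layer $\{y\le\sqrt{N\eps}\}$ contributes an error of at most $C\sqrt{N\eps}$. Outside it, \eqref{eq:flat1} gives $\abs{g_t-G(t)}\le CN^{-\gamma/2}V^{1/4}$. By \eqref{eq:Qmean}, the error there is at most
\[
CN^{-\gamma/2}\,\E\bigl[Q(N)V_N^{1/4}\bigr]\le CN^{1-\gamma/2}\sqrt\eps\,.
\]
Writing $a_\eps=\E\,Q(N)/\abs M$, we conclude that
\[
\abs{G(t+N)-(1-a_\eps)G(t)}\le CN^{1-\gamma/2}\sqrt\eps\,,
\]
with $C$ independent of $t$ and $N$. We iterate this $j=\lfloor s/(N\sqrt\eps)\rfloor$ times, starting from $G(0)=1$, and treat the remaining interval with \eqref{eq:Qmean}. This gives
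\[
\abs{G(s/\sqrt\eps)-(1-a_\eps)^j}\le CsN^{-\gamma/2}+CN\sqrt\eps\,.
\]
By \eqref{eq:Qmean}, $ja_\eps\to s\frac{\abs\Sigma}{\abs M}\frac2{\sqrt\pi}\frac{F(N)}N$ as $\eps\to0$. Letting first $\eps\to0$ and then $N\to\infty$, we obtain from Lemma~\ref{lem:K} that
\begin{equation}\label{eq:annealed}
\lim_{\eps\to0}G(s/\sqrt\eps)=\exp\Bigl(-\frac{\abs\Sigma}{\abs M}Ks\Bigr)\,.
\end{equation}

\subsubsection{Fluctuations}

Let $n=\lfloor s/\sqrt\eps\rfloor$. For $0\le j\le n$, let $\MM_j$ be the conditional expectation of $m_\eps(n)$ given $(\xi_t)_{t\le j}$. By \eqref{eq:flat2} and \eqref{eq:Qmean}, for $j\ge1$,
\[
\MM_j=\frac1{\abs M}\int_M\theta(j,x)\,g_{n-j}(\xi_j,x)\dd x=G(n-j)\,m_\eps(j-1)+O(\sqrt\eps\,\abs{\log\eps})
\]
in $L^2(\PP)$. The main term is known at time $j-1$. Hence the martingale increment $\MM_j-\MM_{j-1}$ has $L^2$ norm $O(\sqrt\eps\,\abs{\log\eps})$. By \eqref{eq:flat2}, so does $\MM_0-G(n)$. By orthogonality, the variance of $m_\eps(n)$ is at most $C(n+1)\,\eps\,\abs{\log\eps}^2$, which tends to zero. Together with \eqref{eq:Qmean} and \eqref{eq:annealed}, this proves \eqref{eq:quenched}.

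\subsubsection{The transfer velocity}

To integrate \eqref{eq:annealed} over $s$, we need a tail bound. Let $n=\lceil\eps^{-1/2}\rceil$. By \eqref{eq:moments}, $\E_\xi V_n\le\frac12V(\xi)+C_4$. We claim that, for some $c>0$ and all small $\eps$,
\[
g_n(\xi,x)\le1-c\qquad\text{for all }x\in M\text{ and all }\xi\text{ with }V(\xi)\le4C_4\,.
\]
If $y(x)\ge r\sqrt\eps$ with $r$ large and fixed, this follows from \eqref{eq:flat1}, \eqref{eq:annealed} and $K>0$. If $y(x)\le r\sqrt\eps$, it follows from \eqref{eq:hit} on the interval $[0,1]$ and Assumption~\ref{ass:moments}. Now put $\eta=c/(2C_4)$. Distinguishing whether or not $V(\xi)\le4C_4$, we find $c'>0$ with
\[
\E_z[1+\eta V_n;\,\zeta>n]\le g_n(z)+\eta\bigl(\tfrac12V(\xi)+C_4\bigr)\le(1-c')\bigl(1+\eta V(\xi)\bigr)
\]
for all $z$. Iteration gives $G(jn)\le C(1-c')^j$. By dominated convergence and \eqref{eq:annealed},
\[
\lim_{\eps\to0}\sqrt\eps\int_0^\infty G(t)\dd t=\frac{\abs M}{K\abs\Sigma}\,.
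\]
This is \eqref{eq:law}, and the proof of Theorem~\ref{thm:main} is complete.\qed

\appendix

\section{Stochastic Navier--Stokes flows}\label{app:sns}

Here we prove Theorem~\ref{thm:sns}. Put $q=\alpha-2\ge4$, $\X=\HH^q\subset C^2$ and $\xi_t=u_t$. We use the following standard facts about \eqref{eq:sns} on $\T^d$, whose proofs are unaffected by the reflection symmetry; see \cite[Ch.~2]{KS} and, for the hyperviscous model, \cite{BBPS}.

The noise operator is Hilbert--Schmidt into $\HH^q$, and the equation defines a Markov process with continuous paths in $\HH^q$ that has a stationary law. The solution depends on $u_0\in\HH^q$ and on the stochastic convolution, which lies in $C([0,n];\HH^{q+1})$. This dependence is Lipschitz on bounded sets, both as a map into $C([0,n];\HH^q)$ and as a map into $C([t_0,n];\HH^{q+1})$ for $t_0>0$. One may take $t_0=0$ if $u_0$ is measured in $\HH^{q+1}$. Unforced solutions decay exponentially in $\HH^{q+1}$, uniformly for $u_0$ in bounded subsets of $\HH^q$.

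The stochastic convolution is Gaussian, with full support among paths starting at zero. We thus have the following \emph{support property}. With positive probability, the solution stays within any prescribed distance, in the norms above, of the deterministic solution driven by a given smooth force. This probability is bounded below on bounded sets of initial data.

\subsection{Moment bounds}

\begin{lemma}
Assumption~\ref{ass:moments} holds with a function $V$ whose sublevel sets are bounded in $\HH^q$.
\end{lemma}

\begin{proof}
Let $j=3-d$. The nonlinearity is orthogonal to $u$ in $\HH^j$, and $(\mathcal Au,u)_j\ge c\norm u_2^2$. The product estimate and $H^2\subset L^\infty$ give
\[
\abs{(u\cdot\nabla u,u)_q}\le C\norm{u\otimes u}_{H^q}\norm u_{q+1}\le C\norm u_2\norm u_q\norm u_{q+1}\,.
\]
Define
\[
\Psi=C_5\norm u_j^2+\log(1+\norm u_q^2)\,,\qquad\mathcal D=\norm u_2^2+\frac{\norm u_{q+1}^2}{1+\norm u_q^2}\,.
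\]
For large $C_5$, It\^o's formula gives $\dd\Psi\le(C-c\mathcal D)\dd t+\dd\MM$, where $\MM$ is a local martingale with $\dd[\MM]\le C(1+\mathcal D)\dd t$.

Next, $\Psi+\norm u_{C^1}\le C(1+\mathcal D)$. This is clear if $\norm u_q\le1$. Otherwise $\Lambda=\norm u_{q+1}/\norm u_q$ satisfies $\Lambda^2\le2\mathcal D$. Convexity of $r\mapsto\log\norm u_r$ gives $\norm u_3\le\Lambda\norm u_2$ and $\norm u_q\le\Lambda^{q-2}\norm u_2$, and the bound follows from $H^3\subset C^1$. Hence, for some $c_1\in(0,1]$,
\[
\dd\Psi\le\bigl(C-c_1(\Psi+\norm u_{C^1}+\mathcal D)\bigr)\dd t+\dd\MM\,.
\]
Multiply by $e^{c_1(t-1)}$ and set $\MM'_t=\int_0^te^{c_1(s-1)}\dd\MM_s$. For some $\eta>0$ and all $t\le1$, we obtain
\[
e^{c_1(t-1)}\Psi(u_t)+\frac{c_1}eI_t\le e^{-c_1}\Psi(u_0)+C+\MM'_t-\frac\eta2[\MM']_t\,.
\]
The process $\exp(\eta\MM'-\frac{\eta^2}2[\MM'])$ is a supermartingale. Its expectation at $t=1$ gives the first part of the assumption, with $V=e^{\eta\Psi}$, $b=\eta c_1/e$ and $\vartheta=e^{-c_1}$. Its maximal inequality gives the second part.
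\end{proof}

\subsection{Steering and coupling a particle}

We treat two cases at once. In the \emph{interior case}, $x_*$ is a fixed interior point and $Y_t=\Phi_tx$. In the \emph{surface case}, it suffices by symmetry to consider the component $\{x_d=0\}$. There we take $x_*=0$ and $Y_t=(\Phi_tx,\ell_t)$, with $\ell_t=\ell_0+\log J_t$. In both cases $Y$ has $d$ coordinates and solves $\dot Y=\mathcal F(u,Y)$. The map $\mathcal F$ is linear in $u$, and it is bounded and Lipschitz in $Y$ with constants $C\norm u_q$.

\begin{lemma}\label{lem:steer}
Let $S$ be a compact subset of the interior or the component $\{x_d=0\}$, and let $R,\delta>0$. There are $n\in\mathbb N$ and $c>0$ such that, whenever $\norm{u_0}_q\le R$ and $x\in S$,
\[
\PP_{u_0}\bigl(\norm{u_n}_{q+1}<\delta,\ \abs{\Phi_nx-x_*}<\delta\bigr)\ge c\,.
\]
\end{lemma}

\begin{proof}
Unforced solutions satisfy $\int_0^\infty\norm{u_t}_{C^1}\dd t\le C(R)$. By \eqref{eq:taylor}, they keep the particle in a compact set $S'$ of the same type as $S$. For each $x'\in S'$ there is a smooth field in $\HH^0$ that equals $x_*-x'$ along a segment from $x'$ to $x_*$. In the interior case, cut off a potential of the constant field and reflect. In the surface case, take $(x_*-x')\cos x_d$. Multiply the field by a bump function on $(0,1)$ with integral one. The result is a smoothly forced solution that takes $(0,x')$ to $(0,x_*)$.

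The same force takes a neighborhood of $(0,x')$ to within $\delta/2$ of $(0,x_*)$, and finitely many such neighborhoods cover $\{0\}\times S'$. After a long enough unforced period, every initial state under consideration lies in one of them. Thus finitely many forces on a common interval $[0,n]$ suffice, and the support property concludes the proof.
\end{proof}

The next proof is a coupling by change of measure with a feedback that becomes singular at the final time; see \cite{Wang} for this technique.

\begin{lemma}\label{lem:couple}
There are $\delta,c>0$ with the following property. Consider two initial states whose velocities have $\HH^{q+1}$ norm less than $\delta$ and whose particles lie within $\delta$ of $x_*$. In the surface case, assume also that $\abs{\ell_0-\ell_0'}<\delta$. Then the two laws of $(u_1,Y_1)$ have total variation distance at most $1-c$.
\end{lemma}

\begin{proof}
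There is a linear map $\Xi$ from $\R^d$ to the smooth fields in $\HH^0$ such that $\mathcal F(\Xi a,Y)=a$ when the particle is at $x_*$. In the interior case, use the cut-off fields above. In the surface case, take
\[
\Xi a=\sum_{i<d}a_i\cos x_d\,e_i+a_d\,(\sin x_1\cos x_d\,e_1-\cos x_1\sin x_d\,e_d)\,.
\]
Choose a small $\delta_1$ such that $\mathcal F(\Xi a,Y)\cdot a\ge\frac12\abs a^2$ when the particle is within $2\delta_1$ of $x_*$.

Let $(u,Y)$ start from the first initial state. Let $\varsigma$ be the first time at which $\norm u_{q+1}\ge1$ or the particle is at distance $\delta_1$ from $x_*$. By the support property with zero force, $\varsigma>1$ has probability at least $2c$, with $c>0$ independent of small $\delta$.

For $t<\varsigma\wedge1$ we construct an adapted pair $(u',Y')$ from the second initial state. Let $\omega(t)=N/(1-t)$ with $N$ large, and let $\eta=Y'-Y$. Set
\begin{gather*}
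u'=u+w+v\,,\qquad w=-\omega\,\Xi\eta\,,\qquad\dot Y'=\mathcal F(u',Y')\,,\\
\partial_tv+\mathcal Av+\Pi(u'\cdot\nabla u'-u\cdot\nabla u)=-\omega v\,,\qquad v_0=u_0'-u_0-w_0\,.
\end{gather*}
For each path of $u$, this is a locally well-posed system for $(v,\eta)$. Write $\norm\cdot$ for $\norm\cdot_{q+1}$, and recall that $q+2=\alpha$. As long as $\norm{w+v}\le1$ and $\abs\eta\le\delta_1$, the choice of $\Xi$ and the algebra property of $H^q$ give
\begin{align*}
\frac{\dd}{\dd t}\abs\eta^2&\le-\omega\abs\eta^2+C\abs\eta^2+C\norm v\abs\eta\,,\\
\frac{\dd}{\dd t}\norm v^2+\nu\norm v_\alpha^2&\le-2\omega\norm v^2+C\norm v^2+C\omega^2\abs\eta^2\,,
\end{align*}
with $C$ independent of $N$. Let $\mathcal E=\omega^2\norm v^2+\omega^{7/2}\abs\eta^2$. Since $\dot\omega=\omega^2/N$ and $\omega\ge N$, we can fix $N$ so that
\begin{equation}\label{eq:energy}
\dot{\mathcal E}+\nu\omega^2\norm v_\alpha^2\le\Bigl(-\omega+\frac{7\omega}{2N}+C\omega^{3/4}\Bigr)\mathcal E\le0\,.
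\end{equation}
Thus $\mathcal E\le\mathcal E(0)\le C\delta^2$, and so $\norm w+\norm v+\abs\eta\le C\delta\,\omega^{-3/4}$. For small $\delta$, the construction therefore continues up to $\varsigma\wedge1$. On $\{\varsigma>1\}$ it ends with $(u_1',Y_1')=(u_1,Y_1)$.

The field $u'$ solves \eqref{eq:sns} with the additional force $h=\partial_tw+\mathcal Aw-\omega v$. After time $\varsigma$, we continue it with $h=0$. Before that time,
\[
\norm{\partial_tw+\mathcal Aw}_\alpha\le C(\omega^2\abs\eta+\omega\norm v)\le C\delta\,\omega^{1/4}\,.
\]
Together with \eqref{eq:energy}, this gives $\int_0^1\norm h_\alpha^2\dd t\le C\delta^2$ almost surely. By Girsanov's theorem and Pinsker's inequality, the law of $(u_1',Y_1')$ is within $C\delta$, in total variation, of the law of the true solution from the second initial state. The distance in the lemma is therefore at most $1-2c+C\delta$, which is at most $1-c$ for small $\delta$.
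\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sns}]
Assumption~\ref{ass:moments} was checked above. Assumption~\ref{ass:irred} follows from Lemmas~\ref{lem:steer} and~\ref{lem:couple} by the Markov property. In particular, the stationary law is unique.

Suppose that Assumption~\ref{ass:compr} fails. Then there is an initial state $z$ on the surface from which $\log J_n+\phi(Z_n)=\phi(z)$ almost surely for all $n$. The laws of $(Z_n,\ell_n)$ started from $(z,0)$ and from $(z,\delta/2)$ are then mutually singular for every $n$. However, these two processes agree up to a constant shift of $\ell$ by $\delta/2$. By Lemma~\ref{lem:steer}, at some time $n$ they satisfy the hypotheses of Lemma~\ref{lem:couple} with positive probability. Their laws at time $n+1$ are therefore not mutually singular, a contradiction.
\end{proof}

\section{Harris' theorem}\label{app:harris}

We have used the following quantitative form of Harris' theorem.

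\begin{theorem}[\cite{HM,HMS}]
Let $P$ be a Markov kernel on a Polish space, and let $W\ge1$ be a finite measurable function with $PW\le\lambda W+C_*$ for some $\lambda<1$. There is $R=R(\lambda,C_*)$ with the following property. Suppose that, for some $n\in\mathbb N$ and $c>0$, the laws $P^n(z,\cdot)$ and $P^n(z',\cdot)$ have total variation distance at most $1-c$ for all $z,z'\in\{W\le R\}$. Then $P$ has a unique invariant law $\varpi$, and
\[
\Bigl\lvert P^jf-\int f\dd\varpi\Bigr\rvert\le C'e^{-c'j}W\qquad\text{for all }j\ge0\text{ and }\abs f\le W\,,
\]
where $C',c'>0$ depend only on $\lambda$, $C_*$, $n$ and $c$.
\end{theorem}

\begin{thebibliography}{99}\small

\bibitem{Angelo} J.~B. Angelo, E.~N. Lightfoot, and D.~W. Howard. Generalization of the penetration theory for surface stretch: application to forming and oscillating drops. \emph{AIChE J.} 12 (1966).

\bibitem{BS} P.~H. Baxendale and D.~W. Stroock. Large deviations and stochastic flows of diffeomorphisms. \emph{Probab. Theory Related Fields} 80 (1988).

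\bibitem{BBPS} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith. Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes. \emph{Probab. Theory Related Fields} 179 (2021).

\bibitem{Danckwerts} P.~V. Danckwerts. Significance of liquid-film coefficients in gas absorption. \emph{Ind. Eng. Chem.} 43 (1951).

\bibitem{DY} A.~B. Dieker and B.~Yakir. On asymptotic constants in the theory of extremes for Gaussian processes. \emph{Bernoulli} 20 (2014).

\bibitem{Fredriksson} S.~T. Fredriksson, L.~Arneborg, H.~Nilsson, Q.~Zhang, and R.~A. Handler. An evaluation of gas transfer velocity parameterizations during natural convection using DNS. \emph{J. Geophys. Res. Oceans} 121 (2016).

\bibitem{FK} M.~Freidlin and L.~Koralov. Perturbations of parabolic equations and diffusion processes with degeneration: boundary problems, metastability, and homogenization. \emph{Ann. Probab.} 51 (2023). arXiv:2112.14224.

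\bibitem{HM} M.~Hairer and J.~C. Mattingly. Yet another look at Harris' ergodic theorem for Markov chains. In \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.

\bibitem{HMS} M.~Hairer, J.~C. Mattingly, and M.~Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem{Higbie} R.~Higbie. The rate of absorption of a pure gas into a still liquid during short periods of exposure. \emph{Trans. AIChE} 31 (1935).

\bibitem{KK} D.~Karrasch and J.~Keller. A geometric heat-flow theory of Lagrangian coherent structures. \emph{J. Nonlinear Sci.} 30 (2020).

\bibitem{KL} L.~Koralov and C.~Liu. Limiting behavior of randomly perturbed diffusions with invariant repelling surfaces. arXiv:2602.07157, 2026.

\bibitem{KS} S.~Kuksin and A.~Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.

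\bibitem{Levich} V.~G. Levich. \emph{Physicochemical Hydrodynamics}. Prentice-Hall, 1962.

\bibitem{McCready} M.~J. McCready, E.~Vassiliadou, and T.~J. Hanratty. Computer simulation of turbulent mass transfer at a mobile interface. \emph{AIChE J.} 32 (1986).

\bibitem{SKJ} N.~Schilling, D.~Karrasch, and O.~Junge. Heat-content and diffusive leakage from material sets in the low-diffusivity limit. \emph{Nonlinearity} 34 (2021).

\bibitem{Szeri} A.~J. Szeri. Boundary layers at a dynamic interface: air-sea exchange of heat and mass. \emph{J. Geophys. Res. Oceans} 122 (2017).

\bibitem{Nagy} B.~Sz.-Nagy. \"Uber Integralungleichungen zwischen einer Funktion und ihrer Ableitung. \emph{Acta Sci. Math. (Szeged)} 10 (1941).

\bibitem{Turney} D.~E. Turney and S.~Banerjee. Air--water gas transfer and near-surface motions. \emph{J. Fluid Mech.} 733 (2013).

\bibitem{Wang} F.-Y. Wang. \emph{Harnack Inequalities for Stochastic Partial Differential Equations}. Springer, 2013.

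\bibitem{Wanninkhof} R.~Wanninkhof. Relationship between wind speed and gas exchange over the ocean. \emph{J. Geophys. Res.} 97 (1992).

\end{thebibliography}

\end{document}
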